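\documentclass[11pt]{article}

\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{mathpazo}
\usepackage[a4paper,margin=2.5cm]{geometry}
\usepackage{parskip}
\usepackage[shortlabels]{enumitem}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[hidelinks]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{problem}[theorem]{Problem}

\newcommand{\pr}{\mathbb{P}}
\newcommand{\ev}{\mathbb{E}}
\newcommand{\ind}{\mathbf{1}}
\newcommand{\cO}{\mathcal O}
\newcommand{\X}{\mathcal X}
\DeclarePairedDelimiter{\abs}{\lvert}{\rvert}

\title{Counting edge-colourings and 1-factorisations via entropy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
  By a classical theorem of Vizing, the edges of a graph of maximum degree $\Delta$ can be properly coloured with $\Delta+1$ colours. We estimate the number of ways to do so: for every $q \ge \Delta+1$, a graph with $n$ vertices and $m$ edges has $e^{\cO(n \log^3 q)} \, q^{-m} \prod_v q!/(q-d(v))!$ proper $q$-edge-colourings. We deduce that every $d$-regular graph of even order $n$ whose non-trivial eigenvalues are at most $d^{1-\varepsilon}$ in absolute value has $((1+o(1)) d/e^2)^{dn/2}$ 1-factorisations. This closes the gap of $2^{dn/2}$ between a lower bound of Ferber and Jain and the upper bound of Linial and Luria. The proof combines an entropy bound on the number of cycles with a version of Vizing's recolouring argument that can be run backwards.
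\end{abstract}

\section{Introduction}

In 1782, Euler counted the Latin squares of order five. In modern terms, a Latin square of order $d$ is a proper edge-colouring\footnote{All graphs are finite and simple. A \emph{$q$-edge-colouring} uses colours from $\{1,\dots,q\}$, and it is \emph{proper} if edges with a common endpoint have distinct colours.} of $K_{d,d}$ with $d$ colours, and the number of such colourings can be estimated with permanents \cite[Chapter 17]{vanlint}. The same method applies to every $d$-regular bipartite graph on $n$ vertices. The bounds of Schrijver \cite{schrijver} and Br\`egman \cite{bregman} show that such a graph has $(d/e^2)^{dn/2} e^{\cO(n \log^2 d)}$ proper $d$-edge-colourings.

We prove an estimate of this kind for all graphs. Vizing \cite{vizing} showed that a graph $G$ of maximum degree $\Delta$ has a proper $q$-edge-colouring whenever $q \ge \Delta+1$, while there may be none for $q = \Delta$. How large is the number $P(G,q)$ of these colourings? Write $(q)_k \coloneqq q(q-1)\cdots(q-k+1)$. If the $m$ edges of $G$ are coloured at random, then the edges at a vertex $v$ get distinct colours with probability $(q)_{d(v)}/q^{d(v)}$. If these events were independent, $P(G,q)$ would be equal to
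\[
    B(G,q) \coloneqq q^{-m} \prod_{v \in V(G)} (q)_{d(v)}.
\]
Our first result says that this prediction is accurate in the entire range of Vizing's theorem.

\begin{theorem}\label{thm:vizing}
    There is a constant $C$ such that for all $q \ge 2$, every graph $G$ on $n$ vertices with maximum degree less than $q$ satisfies
    \[
        e^{-C n \log^3 q} \le \frac{P(G,q)}{B(G,q)} \le e^{C n \log^2 q}.
    \]
    The upper bound also holds if the maximum degree is $q$.
\end{theorem}

In particular, for $d \ge 2$, every $d$-regular graph on $n$ vertices has $(d/e^2)^{dn/2} e^{\cO(n\log^3 d)}$ proper $(d+1)$-edge-colourings. As far as we are aware, the lower bound was not known even with an error of $e^{o(dn)}$. The closest earlier result for arbitrary regular graphs is a counting version of Petersen's theorem due to Lee \cite{lee}, who showed that for even $d$ there are $((1+o(1))d/e^2)^{dn/2}$ decompositions into $2$-factors.

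The error in Theorem~\ref{thm:vizing} is small enough to give information about typical colourings.

\begin{theorem}\label{thm:cycles}
    Let $G$ be a graph on $n$ vertices with maximum degree less than $q$. In a uniformly random proper $q$-edge-colouring of $G$, the expected number of cycles formed by two given colours is $\cO((n \log^3 q)/q)$.
\end{theorem}

Our main application concerns \emph{1-factorisations}, which are partitions of the edges of a graph into perfect matchings. The entropy argument of Linial and Luria \cite{linialluria} shows that a $d$-regular graph on $n$ vertices has at most $((1+o(1))d/e^2)^{dn/2}$ of them as $d \to \infty$. Ferber and Jain \cite{ferberjain} proved that an $(n,d,\lambda)$-graph\footnote{This is a $d$-regular graph on $n$ vertices in which every adjacency eigenvalue except for the largest one has absolute value at most $\lambda$.} of even order and large degree has a 1-factorisation if $\lambda \le d^{1-\varepsilon}$. For $\lambda \le d^{0.9}$, they also obtained the lower bound $((1-o(1))d/(2e^2))^{dn/2}$, which left open the correct constant in the base. The upper bound is known to be tight for $d \ge (1/2+\varepsilon)n$ by work of Ferber, Jain, and Sudakov \cite{fjs}; see \cite{keevash,resolutions} for related counting results in dense and in random hypergraphs. We determine the constant for all graphs covered by the existence theorem of Ferber and Jain, however large $n$ is compared to $d$.

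\begin{theorem}\label{thm:factorisations}
    For every $\varepsilon > 0$ there are $c > 0$ and $d_0$ with the following property. If $n$ is even, $d \ge d_0$, and $\lambda \le d^{1-\varepsilon}$, then the number of 1-factorisations of every $(n,d,\lambda)$-graph is
    \[
        \left(\bigl(1+\cO(d^{-c})\bigr) \frac{d}{e^2}\right)^{dn/2}.
    \]
\end{theorem}

Section~\ref{sec:prelims} collects our probabilistic tools and notation. We outline the strategy and prove Theorems~\ref{thm:vizing} and~\ref{thm:cycles} in Section~\ref{sec:colourings}, and we prove Theorem~\ref{thm:factorisations} in Section~\ref{sec:factorisations}. Section~\ref{sec:open} contains two open problems.

\section{Entropy and the local lemma}\label{sec:prelims}

The entropy of a random variable $X$ is at most $-\ev \log Q(X)$ for every probability distribution $Q$. We use this principle in the following form, in which $Q$ is itself random.

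\begin{lemma}\label{lem:entropy}
    Let $f$ be a positive function on a finite set $\X$, and let $Q$ be a random positive function on $\X$ with $\sum_{x} Q(x) \le 1$. If $\ev \log(f(x)/Q(x)) \le K$ for every $x \in \X$, then $\sum_x f(x) \le e^K$.
\end{lemma}

\begin{proof}
    Jensen's inequality gives $f(x) \le e^K \exp(\ev \log Q(x)) \le e^K \ev Q(x)$. Now sum over $x$.
\end{proof}

The remaining tools are only needed in Section~\ref{sec:factorisations}; see \cite{alonspencer}. By Hoeffding's inequality, a sum of at most $N$ independent indicator variables differs from its mean by more than $t$ with probability at most $2e^{-2t^2/N}$. By the Chernoff bounds, if $Y$ is a sum of independent variables with values in $[0,2]$ and $0 < \gamma < 1$ is fixed, then $\pr(Y \ge (1+\gamma)\mu) \le e^{-\Omega(\mu)}$ for $\mu \ge \ev Y$, and $\pr(Y \le (1-\gamma)\mu) \le e^{-\Omega(\mu)}$ for $0 \le \mu \le \ev Y$. We also need the Lov\'asz local lemma.

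\begin{lemma}\label{lem:lll}
    Let $D \ge 1$. Suppose that each of $N$ events has probability at most $1/(e(D+1))$ and is mutually independent of all but at most $D$ of the others. Then none of the events occurs with probability at least $(1-1/(D+1))^N$.
\end{lemma}

\textbf{Notation.} Logarithms are natural unless a base is given. We write $V(M)$ for the set of vertices covered by a matching $M$, and $G - F$ for the graph obtained from $G$ by deleting the edges of $F$. For disjoint vertex sets $S$ and $T$, we denote the number of edges of $G$ between them by $e_G(S,T)$, and the number of edges inside $S$ by $e_G(S)$. A \emph{partial $q$-colouring} is a proper $q$-edge-colouring of a subset of the edges. A colour is \emph{missing} at $v$ if no edge at $v$ has this colour.

\section{Number of edge-colourings of a graph}\label{sec:colourings}

We construct colourings one colour at a time. Suppose that $r \ge 2$ colours remain and that the uncoloured edges form a graph $G$ with $n$ vertices, $m$ edges, and maximum degree at most $r$. Each edge should get the next colour with probability about $1/r$, so a vertex $v$ should miss this colour with probability about
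\[
    b(v) \coloneqq 1 - d(v)/r.
\]
For a function $a \colon V(G) \to [0,\infty)$ and a matching $M$, define
\[
    w_a(M) \coloneqq r^{-\abs{M}} \prod_{v \notin V(M)} a(v).
\]
A short calculation shows that $B(G-M,r-1)$ is close to $e^{m/r} w_b(M) B(G,r)$. So we would like the total weight of all matchings to be close to $e^{-m/r}$. This is false in general, since there may be no matching that covers all vertices of degree $r$.

We therefore pass to a structure that can be counted with permanents. Direct every edge of $G$ in both ways. A \emph{path-cycle factor} is a set $\sigma$ of arcs in which every vertex has at most one outgoing and at most one incoming arc. Let $c(\sigma)$ be its number of directed cycles, including those of length two, and let
\[
    w_a(\sigma) \coloneqq r^{-\abs{\sigma}} \prod_{v \text{ has no outgoing arc}} a(v) \prod_{v \text{ has no incoming arc}} a(v).
\]
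Path-cycle factors without odd cycles correspond to pairs of matchings. The total weight of all path-cycle factors is bounded from below by the following theorem of Egorychev \cite{egorychev} and Falikman \cite{falikman}.

\begin{theorem}\label{thm:vdw}
    The permanent of a doubly stochastic matrix of order $N$ is at least $N!/N^N \ge e^{-N}$.
\end{theorem}

Christoph, Dragani\'c, Gir\~ao, Hurley, Michel, and M\"uyesser \cite{cyclefactors} compared Theorem~\ref{thm:vdw} with an entropy upper bound to show that a random cycle-factor of an $r$-regular digraph has $\cO((n \log r)/r)$ cycles on average. We need a weighted version of their result for irregular graphs. It allows us to break all cycles at the cost of leaving $\cO((n\log r)/r)$ edges uncoloured. Summed over all colours, this gives roughly $B(G,q)$ partial colourings with $\cO(n \log^2 q)$ uncoloured edges.

Vizing's argument then colours these edges one by one. A single step may recolour a fan of about $q$ edges and an arbitrarily long path, so one might fear that many partial colourings lead to the same result. However, if we keep track of one missing colour at every vertex, then each step can be undone from $\cO(\log q)$ bits. This gives the error term in Theorem~\ref{thm:vizing}.

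We begin with the correspondence between matchings and path-cycle factors, which is a weighted form of an observation used by Alon and Friedland \cite{alonfriedland}.

\begin{lemma}\label{lem:pairs}
    There is a bijection between ordered pairs $(M,M')$ of matchings and path-cycle factors $\sigma$ without odd cycles such that $\sigma$ is an orientation of the multigraph $M + M'$. It satisfies $w_a(\sigma) = w_a(M) w_a(M')$ for every $a$.
\end{lemma}

\begin{proof}
    On both sides, the underlying multigraph consists of isolated vertices, double edges, paths, and even cycles of length at least four. Each path and each such cycle can be split into $M$ and $M'$ in two ways, and can be directed in two ways. For the other components there is no choice. A vertex $v$ of degree $j$ in the multigraph contributes $a(v)^{2-j}$ to both weights.
\end{proof}

Next, we estimate
\[
    W(\theta) \coloneqq \sum_\sigma \theta^{c(\sigma)} w_b(\sigma),
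\]
where $\sigma$ ranges over all path-cycle factors. For the lower bound we border the adjacency matrix, as in \cite{gurvits}. For the upper bound we expose the arcs in a random order, following Radhakrishnan \cite{radhakrishnan}. Weighted forms of this argument appear in \cite{cucklerkahn,anarirezaei}, and the fact that only one choice per step can close a cycle is used as in \cite{cyclefactors}.

\begin{proposition}\label{prop:weights}
    We have $W(1) \ge e^{-2m/r}$ and $W(2) \le e^{-2m/r + 5(n \log r)/r}$. Consequently, for $0 < \theta \le 1$,
    \[
        W(\theta) \ge \exp\left(-\frac{2m}{r} - \frac{5 n \log r}{r} \log_2 \frac{1}{\theta}\right).
    \]
\end{proposition}

\begin{proof}
    Let $A$ be the adjacency matrix of $G$, and let $s \coloneqq \sum_v b(v) = n - 2m/r$. If $s = 0$, then $W(1)$ is the permanent of $A/r$ and the first claim is Theorem~\ref{thm:vdw}. If $s$ is a positive integer, add $s$ new rows and $s$ new columns to $A/r$. The entry in a new row and column $v$, or in row $v$ and a new column, is $b(v)/s$, and all other new entries are zero. This matrix is doubly stochastic, and its permanent is
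    \[
        \left(\frac{s!}{s^s}\right)^2 \sum_{\abs{\sigma} = n-s} w_b(\sigma) \le (es)^2 e^{-2s} \, W(1).
    \]
    By Theorem~\ref{thm:vdw} this is at least $e^{-n-s}$, so $W(1) \ge e^{-2m/r}/(es)^2$. For arbitrary $s > 0$, apply this to $N$ disjoint copies of $G$, where $r$ divides $N$. We get $W(1)^N \ge e^{-2mN/r}/(eNs)^2$, and the first claim follows as $N \to \infty$.

    For the second claim, define
    \[
        p_u(x) \coloneqq b(u) + \frac{d(u) x + 1}{r} \qquad \text{for } u \in V(G) \text{ and } x \in [0,1].
    \]
    Note that $r p_u(x) \ge rx + 1$. Choose independent uniform times $t_v \in [0,1]$. Given these times, generate a path-cycle factor by visiting the vertices in decreasing order of $t_v$. When $v$ is visited, it picks one of the following options with probability proportional to its weight.
    \begin{itemize}
        \item It gets no outgoing arc. This option has weight $b(v)$.
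        \item It sends an arc to a neighbour $u$ that has no incoming arc yet. This option has weight $2/(r p_u(t_v))$ if the arc closes a cycle, and weight $1/(r p_u(t_v))$ otherwise.
    \end{itemize}
    If the total weight is zero, the process stops without an output. Let $Q(\sigma)$ be the probability, given the times, that the output is $\sigma$.

    Fix $\sigma$ with $w_b(\sigma) > 0$, and let $S_v$ be the total weight of the options of $v$ in the run that produces $\sigma$. Put $\tau_u \coloneqq t_v$ if $(v,u) \in \sigma$, and $\tau_u \coloneqq 0$ if $u$ has no incoming arc in $\sigma$. Every cycle of $\sigma$ is closed exactly once and $b(u) \le p_u(0)$, so
    \begin{equation}\label{eq:ratio}
        \log \frac{2^{c(\sigma)} w_b(\sigma)}{Q(\sigma)} \le \sum_u \log p_u(\tau_u) + \sum_v \log S_v.
    \end{equation}
    A neighbour $u$ is an option for $v$ exactly if $t_v \ge \tau_u$. At most one option closes a cycle, namely the first vertex of the path that currently ends at $v$. Therefore,
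    \begin{equation}\label{eq:options}
        \log S_v \le S_v - 1 \le -\frac{d(v)}{r} + \frac{1}{r t_v + 1} + \sum_{u \in N(v)} \frac{\ind_{t_v \ge \tau_u}}{r p_u(t_v)}.
    \end{equation}
    The second term on the right has expectation $\log(r+1)/r$. We group the terms in the last sum according to $u$. If $(v,u) \in \sigma$, the corresponding term again has expectation at most $\log(r+1)/r$. For every other neighbour $v$ of $u$, the time $t_v$ is independent of $\tau_u$. Given $\tau_u$, the expected total contribution of these neighbours is thus at most
    \[
        \int_{\tau_u}^1 \frac{d(u)}{r p_u(x)} \, dx = \log\left(1 + \frac{1}{r}\right) - \log p_u(\tau_u).
    \]
    When we insert \eqref{eq:options} into \eqref{eq:ratio} and take expectations, the terms $\log p_u(\tau_u)$ cancel. Hence
    \[
        \ev \log \frac{2^{c(\sigma)} w_b(\sigma)}{Q(\sigma)} \le -\frac{2m}{r} + \frac{n}{r} \bigl(1 + 2\log(r+1)\bigr) \le -\frac{2m}{r} + \frac{5n \log r}{r},
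    \]
    and Lemma~\ref{lem:entropy} gives the second claim.

    Finally, let $L \coloneqq \log_2(1/\theta)$. H\"older's inequality gives $W(1)^{L+1} \le W(\theta) W(2)^L$, which implies the last claim.
\end{proof}

To bound the number of colourings from above, we remove two colours at a time. For a proper $q$-edge-colouring $\varphi$, let $\kappa(\varphi)$ be the total number of cycles formed by the $\lfloor q/2 \rfloor$ pairs of colours $\{q,q-1\}, \{q-2,q-3\}, \dots$

\begin{proposition}\label{prop:upper}
    If $q \ge 2$ and $G$ has $n$ vertices and maximum degree at most $q$, then
    \[
        \sum_\varphi 2^{\kappa(\varphi)} \le e^{\cO(n \log^2 q)} B(G,q),
    \]
    where $\varphi$ ranges over all proper $q$-edge-colourings of $G$.
\end{proposition}

\begin{proof}
    Let $\rho_r$ be the maximum of $\sum_\varphi 2^{\kappa(\varphi)} / B(G,r)$ over all graphs $G$ on $n$ vertices with maximum degree at most $r$, where the sum is over proper $r$-edge-colourings. If $r \le 2$, then $G$ has at most $n$ edges, and so $\rho_r \le 8^n$.

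    Let $r \ge 3$, and let $G$ have $m$ edges. The colours $r$ and $r-1$ form disjoint matchings $M$ and $M'$ such that $G' \coloneqq G - M - M'$ has maximum degree at most $r-2$. If $v$ lies in $j$ edges of $M \cup M'$, then
    \[
        (r-2)_{d(v)-j} = \frac{(r)_{d(v)+2-j}}{r(r-1)} \le \frac{r}{r-1} \cdot (r)_{d(v)} \cdot r^{-j} b(v)^{2-j}.
    \]
    Since $m \le rn/2$, we also have $(r-2)^{-\abs{E(G')}} \le r^{-m+\abs{M}+\abs{M'}} e^{2m/r + \cO(n/r)}$. Multiplying these inequalities gives
    \[
        B(G',r-2) \le e^{2m/r + \cO(n/r)} \, w_b(M) \, w_b(M') \, B(G,r).
    \]
    Now sum over $M$ and $M'$, with a factor of two for each cycle of $M \cup M'$. Lemma~\ref{lem:pairs} and Proposition~\ref{prop:weights} show that
    \[
        \sum_\varphi 2^{\kappa(\varphi)} \le \rho_{r-2} \, e^{2m/r + \cO(n/r)} \, W(2) \, B(G,r) \le \rho_{r-2} \, e^{\cO((n \log r)/r)} B(G,r).
    \]
    So $\rho_r \le \rho_{r-2} \, e^{\cO((n\log r)/r)}$, and the result follows from $\sum_{r \le q} (\log r)/r = \cO(\log^2 q)$.
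\end{proof}

For the lower bound, we first allow uncoloured edges at a price. For $0 < \eta \le 1$, let $P_\eta(G,q)$ be the total weight of all partial $q$-colourings of $G$, where a colouring with $k$ uncoloured edges has weight $\eta^k$.

\begin{proposition}\label{prop:partial}
    If $q \ge 2$ and $G$ has $n$ vertices and maximum degree at most $q$, then
    \[
        P_\eta(G,q) \ge e^{-\cO(n \log^2 q \, \log(q/\eta))} B(G,q).
    \]
\end{proposition}

\begin{proof}
    This time, let $\rho_r$ be the minimum of $P_\eta(G,r)/B(G,r)$ over all graphs $G$ on $n$ vertices with maximum degree at most $r$. Clearly, $\rho_1 \ge 1$.

    Let $r \ge 2$, let $G$ be such a graph with $m$ edges, and put $\zeta \coloneqq \eta/r^2$. For a matching $M$, let $X$ be the set of vertices of degree $r$ that are not covered by $M$. Choose a set $U_M$ of at most $\abs{X}$ edges of $G-M$ that covers $X$. Then $G_M \coloneqq G - M - U_M$ has maximum degree at most $r-1$. By giving $M$ colour $r$ and leaving $U_M$ uncoloured, we see that
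    \begin{equation}\label{eq:recursion}
        P_\eta(G,r) \ge \sum_M \eta^{\abs{U_M}} P_\eta(G_M,r-1) \ge \rho_{r-1} \sum_M \eta^{\abs{U_M}} B(G_M,r-1).
    \end{equation}
    Shortening a falling factorial by one term divides it by at most $r$. So, if $v$ lies in $j$ edges of $U_M$,
    \[
        \frac{(r-1)_{d_{G_M}(v)}}{(r)_{d(v)}} \ge r^{-j} \cdot
        \begin{cases}
            1/r & \text{if } v \in V(M), \\
            1 & \text{if } v \in X, \\
            b(v) & \text{otherwise,}
        \end{cases}
    \]
    where the second case uses $j \ge 1$. The values of $j$ sum to at most $2\abs{X}$. Moreover, we have $(r-1)^{-\abs{E(G_M)}} \ge (r-1)^{-m+\abs{M}} \ge r^{-m+\abs{M}} e^{(m-n)/r}$. It follows that
    \begin{equation}\label{eq:step}
        \frac{\eta^{\abs{U_M}} B(G_M,r-1)}{B(G,r)} \ge e^{(m-n)/r} \, r^{-\abs{M}} \zeta^{\abs{X}} \prod_{v \notin V(M) \cup X} b(v) \ge e^{(m-2n)/r} \, w_{b+\zeta}(M).
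    \end{equation}
    The last step holds because $b(v) = 0$ on $X$, while all other uncovered vertices have $b(v) \ge 1/r$ and hence $b(v) + \zeta \le e^{1/r} b(v)$.

    Every path-cycle factor can be obtained from one without cycles by closing some of its paths. The ends of a path from $u$ to $v$ contribute the factor
    \[
        (b(u)+\zeta)(b(v)+\zeta) \ge b(u) b(v) + \zeta^2/r
    \]
    to $w_{b+\zeta}$. The two terms on the right are the contributions to $W(\zeta^2)$ if the path is left open and if it is closed by an arc, respectively. Expanding the product over all paths and using Lemma~\ref{lem:pairs}, we get
    \[
        \Bigl(\sum_M w_{b+\zeta}(M)\Bigr)^2 \ge \sum_{\sigma \colon c(\sigma) = 0} w_{b+\zeta}(\sigma) \ge W(\zeta^2).
    \]
    Together with \eqref{eq:recursion}, \eqref{eq:step}, and Proposition~\ref{prop:weights}, this yields
    \[
        \rho_r \ge \rho_{r-1} \exp\left(-\frac{2n}{r} - \frac{5n\log r}{r} \log_2 \frac{r^2}{\eta}\right).
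    \]
    Multiplying these inequalities for $r = 2, \dots, q$ proves the proposition.
\end{proof}

It remains to colour the uncoloured edges. Suppose that $G$ has maximum degree less than $q$. A \emph{marked colouring} is a pair $(\varphi,\pi)$ where $\varphi$ is a partial $q$-colouring and $\pi$ assigns to each vertex $v$ a colour that is missing at $v$, its \emph{mark}. Every partial $q$-colouring can be marked in at least one and at most $q^n$ ways. Let $\Phi(U)$ be the set of marked colourings whose set of uncoloured edges is $U$.

The recolouring in the next proof is that of Vizing \cite{vizing}. Counting the ways to reverse such recolourings is also a tool in the analysis of edge-colouring algorithms \cite{bernshteyndhawan}. The point here is that the marks make the cost of reversing a fan polynomial in $q$.

\begin{lemma}\label{lem:reverse}
    If $xy_0 \in U$, then $\abs{\Phi(U)} \le q^5 \abs{\Phi(U \setminus \{xy_0\})}$.
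\end{lemma}

\begin{proof}
    A \emph{state} $(\varphi,\pi,y,\gamma)$ consists of a marked colouring, a neighbour $y$ of $x$ such that $xy$ is uncoloured, and a colour $\gamma \neq \pi(y)$ that is missing at $y$. If $\beta \coloneqq \pi(y)$ appears on an edge $xy'$, we can \emph{shift} the state as follows. Move the colour $\beta$ from $xy'$ to $xy$, change the mark of $y$ to $\gamma$, and replace $(y,\gamma)$ by $(y',\beta)$. This gives a state, since $\beta$ is now missing at $y'$ and differs from $\pi(y')$. The new state determines the old one: $\beta$ is its last entry, $xy$ is the edge of colour $\beta$ at $x$, and $\gamma$ is the mark of $y$.

    Let $(\varphi,\pi) \in \Phi(U)$. At least two colours are missing at $y_0$, so we can extend $(\varphi,\pi,y_0)$ to a state. We claim that after some number $i < q$ of shifts we reach a state $(\varphi',\pi',y,\gamma)$ in which $x$ and $y$ lie in different components of the subgraph formed by the colours $\pi'(x)$ and $\pi'(y)$.

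    To see this, take a maximal sequence $y_0, \dots, y_k$ of distinct neighbours of $x$ such that $\varphi(xy_{\ell+1}) = \pi(y_\ell)$ for all $\ell < k$. Then $k < q$ and we can shift $k$ times. After $\ell$ shifts, the distinguished neighbour is $y_\ell$, and neither its mark, nor the mark $\alpha \coloneqq \pi(x)$, nor the set of colours at $x$ has changed. If $\beta \coloneqq \pi(y_k)$ is missing at $x$, then the claim holds with $i = k$.

    Otherwise, by maximality, $\beta = \varphi(xy_j) = \pi(y_{j-1})$ for some $1 \le j < k$. Let $F$ be the subgraph formed by the colours $\alpha$ and $\beta$ in $\varphi$. It has maximum degree at most two, and $x$, $y_{j-1}$, and $y_k$ have degree at most one in $F$, so these three vertices do not lie in a common component. The only shift that changes $F$ is the $j$-th one, which replaces $xy_j$ by $xy_{j-1}$. If $y_{j-1}$ is not in the component of $x$, we take $i = j-1$. If it is, then $y_k$ lies in another component, which no shift affects, and we take $i = k$. This proves the claim.

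    In the state given by the claim, write $\alpha \coloneqq \pi'(x)$ and $\beta \coloneqq \pi'(y)$. The component of $x$ in these colours is a path from $x$ to some vertex $z$, possibly with $z = x$. Exchange $\alpha$ and $\beta$ on this path. Now $\beta$ is missing at both $x$ and $y$, and we give $xy$ this colour. The sets of missing colours have changed only at $x$, $y$, and $z$, and we mark each of these vertices with its least missing colour. The result belongs to $\Phi(U \setminus \{xy_0\})$.

    We can recover $(\varphi,\pi)$ from this result and the five values $i$, $\alpha$, $\beta$, $\gamma$, and $\pi'(z)$. Indeed, uncolouring the edge of colour $\beta$ at $x$ identifies $y$. Exchanging $\alpha$ and $\beta$ on the component of $x$ then identifies $z$ and restores $\varphi'$. We know the old marks of $x$, $y$, and $z$, so we obtain the state $(\varphi',\pi',y,\gamma)$ and can undo the $i$ shifts. There are at most $q$ possibilities for each of the five values.
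\end{proof}

The first two theorems now follow quickly.

\begin{proof}[Proof of Theorem~\ref{thm:vizing}]
    The upper bound is contained in Proposition~\ref{prop:upper}. For the lower bound, repeated applications of Lemma~\ref{lem:reverse} give $\abs{\Phi(U)} \le q^{5\abs{U}} \abs{\Phi(\emptyset)} \le q^{5\abs{U}+n} P(G,q)$. With $\eta \coloneqq q^{-6}$, we get
    \[
        P_\eta(G,q) \le \sum_{U \subseteq E(G)} \eta^{\abs{U}} \abs{\Phi(U)} \le \left(1+\frac{1}{q}\right)^{\abs{E(G)}} q^n P(G,q) \le (eq)^n P(G,q).
    \]
    By Proposition~\ref{prop:partial}, the left-hand side is at least $e^{-\cO(n\log^3 q)} B(G,q)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:cycles}]
    Let $\varphi$ be a uniformly random proper $q$-edge-colouring. Jensen's inequality, Proposition~\ref{prop:upper}, and Theorem~\ref{thm:vizing} give $2^{\ev \kappa(\varphi)} \le \ev\, 2^{\kappa(\varphi)} \le e^{\cO(n\log^3 q)}$. By symmetry, all pairs of colours form the same expected number of cycles, and this number is $\ev \kappa(\varphi)/\lfloor q/2 \rfloor$.
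\end{proof}

\section{Number of 1-factorisations of an expander}\label{sec:factorisations}

Let $G$ be as in Theorem~\ref{thm:factorisations}. We may assume that $\varepsilon \le 1/4$, that $\lambda = d^{1-\varepsilon}$, and that $d$ is sufficiently large. Throughout this section, let
\[
    h \coloneqq d^{1-\varepsilon/4} \qquad \text{and} \qquad \delta \coloneqq d^{-\varepsilon/2}.
\]
Each term in the sequence $d^{2/3}, \lambda, \delta h, \delta d, h, d$ is smaller than the next one by a power of $d$.

We set aside a subgraph $H$ of degree about $h$ and count the colourings of $G-H$ with Theorem~\ref{thm:vizing}. As in \cite{fjs}, the reserved edges are used to turn colour classes into perfect matchings. We have no control over which vertices a colour misses, so we first remove a random $\delta$-fraction of its edges. The uncovered vertices then span a perfect matching in $H$. The graph that is left at the end is close to $H$, and we decompose it with the following theorem of Ferber and Jain \cite[Theorem 1.1]{ferberjain}.

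\begin{theorem}\label{thm:fj}
    For every $\varepsilon' > 0$ and all sufficiently large $r$, every $(n,r,r^{1-\varepsilon'})$-graph with $n$ even has a 1-factorisation.
\end{theorem}

We say that a graph $F$ on $n$ vertices is \emph{$(r,\mu)$-jumbled} if all disjoint vertex sets $S$ and $T$ satisfy
\[
    \abs*{e_F(S,T) - \frac{r}{n} \abs{S} \abs{T}} \le \mu \sqrt{\abs{S}\abs{T}}.
\]
By the expander mixing lemma \cite{alonspencer}, $G$ is $(d,\lambda)$-jumbled. Bilu and Linial \cite{bilulinial} proved the following converse.

\begin{theorem}\label{thm:bl}
    If $0 < \mu \le r$, then every $r$-regular $(r,\mu)$-jumbled graph on $n$ vertices is an $(n,r,\lambda')$-graph with $\lambda' = \cO(\mu(1+\log(r/\mu)))$.
\end{theorem}

We first choose the reserved subgraph.

\begin{lemma}\label{lem:reserve}
    The graph $G$ has an $(h,2\lambda)$-jumbled spanning subgraph $H$ with $\abs{d_H(v) - h} \le d^{2/3}$ for all $v$.
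\end{lemma}

\begin{proof}
    Keep each edge independently with probability $h/d$. The degree condition fails at a given vertex with probability at most $2e^{-2d^{1/3}}$, and this event is independent of all but $d$ of the others. By Lemma~\ref{lem:lll}, it holds at every vertex with probability at least $2^{-n}$. By Hoeffding's inequality, the probability that some disjoint $S$ and $T$ violate
    \begin{equation}\label{eq:cuts}
        \abs*{e_H(S,T) - \frac{h}{d} e_G(S,T)} \le n\sqrt{d}
    \end{equation}
    is at most $3^n \cdot 2e^{-4n} < 2^{-n}$. So some $H$ satisfies both conditions.

    Let $s \coloneqq \sqrt{\abs{S}\abs{T}}$, and recall that $\lambda \ge d^{3/4}$. If $s \ge n d^{-1/4}$, then $n\sqrt{d} \le \lambda s$, and the required bound follows from \eqref{eq:cuts} since $G$ is $(d,\lambda)$-jumbled. Otherwise, both $e_H(S,T)$ and $hs^2/n$ lie between $0$ and $ds^2/n + \lambda s \le 2\lambda s$.
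\end{proof}

Fix such a graph $H$. The next lemma is a simple resilience statement in the spirit of \cite{sudakovvu}.

\begin{lemma}\label{lem:tutte}
    Let $J$ be a subgraph of $H$ with an even number $N \le 1.1 \delta n$ of vertices and minimum degree at least $0.95 \delta h$. Then $J$ has a perfect matching.
\end{lemma}

\begin{proof}
    Otherwise, by Tutte's theorem and parity, there is a vertex set $X$ whose removal from $J$ leaves $k \ge \abs{X}+2$ components. In particular, $\abs{X} \le N/2$. Let $S$ be the union of the $\lfloor k/2 \rfloor$ smallest components. Then $\abs{X}/2 < \abs{S} \le (N - \abs{X})/2$, and so $\abs{S} + \abs{X} \le 3N/4$.

    Some bipartition of $S$ contains half of the edges inside $S$, so $2e_J(S) \le h\abs{S}^2/n + 4\lambda\abs{S}$. Also, $e_J(S,X) \le h\abs{S}\abs{X}/n + 3\lambda\abs{S}$. Every edge that leaves $S$ ends in $X$, so the average degree of the vertices in $S$ is at most
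    \[
        \frac{h}{n} (\abs{S} + \abs{X}) + 7\lambda \le 0.825 \delta h + 7\lambda < 0.95 \delta h,
    \]
    which is a contradiction.
\end{proof}

Let $q$ be the maximum degree of $G-H$ plus one, so $d - 2h \le q \le d$. We now show that every colouring of $G-H$ is close to a 1-factorisation of $G$.

\begin{proposition}\label{prop:complete}
    For every proper $q$-edge-colouring $\varphi$ of $G-H$, there is a proper $d$-edge-colouring of $G$ that agrees with $\varphi$ on all but $\cO(\delta d n)$ edges of $G-H$.
\end{proposition}

\begin{proof}
    Let $M_\alpha$ be the set of edges of colour $\alpha$ in $\varphi$. Call $\alpha$ \emph{good} if it is missing at no more than $\delta n/100$ vertices. At most $3d^{2/3}$ colours are missing at each vertex, so all but $300 d^{2/3}/\delta \le \delta d$ colours are good.

    We treat the good colours one after another. For each good colour $\alpha$, we will \emph{release} a set of edges $M'_\alpha \subseteq M_\alpha$. Let $U_\alpha$ be the set of vertices not covered by $M_\alpha \setminus M'_\alpha$, which has even size. We will find a perfect matching $L_\alpha$ of $H[U_\alpha]$ that avoids the edges \emph{used} by earlier matchings $L_\beta$. Then the sets $(M_\alpha \setminus M'_\alpha) \cup L_\alpha$ are disjoint perfect matchings of $G$.

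    A vertex is \emph{full} if it lies in at least $1000 \delta d$ released edges, and we never release an edge with a full endpoint. So every vertex lies in $\cO(\delta d)$ released edges. It therefore lies in $\cO(\delta d)$ of the sets $U_\alpha$, and in $\cO(\delta d)$ used edges.

    The \emph{test sets} of a vertex $v$ are $N_H(v)$ and, for each colour $\beta$, the set of vertices that $M_\beta$ matches to a vertex of $N_H(v)$. Every test set has size at most $1.01h$. We choose $M'_\alpha$ such that
    \begin{enumerate}[(i)]
        \item every test set contains at most $1.05\delta h$ vertices of $V(M'_\alpha)$, and
        \item every vertex has at least $0.95 \delta h$ unused edges of $H$ to $U_\alpha$.
    \end{enumerate}
    Suppose that this was done for all earlier colours. By (i), every test set contains at most $1.05 \delta h d/(1000 \delta d) \le h/500$ full vertices. Release each edge of $M_\alpha$ without a full endpoint independently with probability $\delta$. For a given test set, the quantity in (i) has expectation at most $1.01 \delta h$. Every vertex $v$ has at least
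    \[
        h - d^{2/3} - \cO(\delta d) - 2h/500 \ge 0.99h
    \]
    neighbours $u$ in $H$ such that $uv$ is unused and neither $u$ nor its partner in $M_\alpha$, if it has one, is full. Each such $u$ lies in $U_\alpha$ with probability at least $\delta$, so the quantity in (ii) has expectation at least $0.99\delta h$.

    By the Chernoff bounds, each of these conditions fails with probability $e^{-\Omega(\delta h)}$. There are $q+2$ conditions for each vertex $v$, and they only depend on edges with an endpoint at distance at most two from $v$ in $G$. Each condition is therefore independent of all but $\cO(d^6)$ others, and by Lemma~\ref{lem:lll} there is a choice of $M'_\alpha$ that satisfies (i) and (ii).

    Summing (i) over the sets $N_H(v)$ gives $(h - d^{2/3}) \abs{V(M'_\alpha)} \le 1.05 \delta h n$. Since $\alpha$ is good, it follows that $\abs{U_\alpha} \le 1.1\delta n$. By (ii) and Lemma~\ref{lem:tutte}, the matching $L_\alpha$ exists.

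    Let $R$ be the graph that remains after all these perfect matchings are deleted from $G$. It is regular, say of degree $r$. It arises from $H$ by deleting the used edges and adding the released edges and the edges whose colour is not good. So the symmetric difference of $R$ and $H$ has maximum degree $\cO(\delta d)$. A graph of maximum degree $k$ has at most $k\sqrt{\abs{S}\abs{T}}$ edges between $S$ and $T$. Hence $r = h + \cO(\delta d)$, and $R$ is $(r,\cO(\delta d))$-jumbled. By Theorem~\ref{thm:bl}, it is an $(n,r,\lambda')$-graph with
    \[
        \lambda' = \cO(d^{1-\varepsilon/2} \log d) \le r^{1-\varepsilon/5},
    \]
    and so it has a 1-factorisation by Theorem~\ref{thm:fj}.

    Give colour $\alpha$ to $(M_\alpha \setminus M'_\alpha) \cup L_\alpha$ for each good $\alpha$, and use the other $r$ colours of $\{1,\dots,d\}$ for the 1-factorisation of $R$. On $G-H$, this differs from $\varphi$ only on released edges and on edges whose colour is not good.
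\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:factorisations}]
    The graph $G-H$ has at most $qn/2$ edges and minimum degree at least $q - 3d^{2/3}$. By Theorem~\ref{thm:vizing} and Stirling's formula,
    \[
        \log P(G-H,q) \ge n \log(q!) - \frac{qn}{2} \log q - \cO(n d^{2/3} \log d) \ge \frac{dn}{2} \log\frac{d}{e^2} - \cO(hn\log d).
    \]
    The number of $q$-edge-colourings of $G-H$ that differ from a given colouring on at most $t = \Theta(\delta dn)$ edges is at most $(e d^2 n/t)^t = e^{\cO(\delta d n\log d)}$. So Proposition~\ref{prop:complete} and the upper bound in Theorem~\ref{thm:vizing} show that
    \[
        -\cO(hn\log d) \le \log P(G,d) - \frac{dn}{2}\log\frac{d}{e^2} \le \cO(n\log^2 d).
    \]
    The number of 1-factorisations of $G$ is $P(G,d)/d!$, and $\log(d!) \le n \log d$. Since $h/d = d^{-\varepsilon/4}$, the theorem follows with $c = \varepsilon/5$.
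\end{proof}

\section{Open problems}\label{sec:open}

An error that is exponential in $n$ cannot be avoided in Theorem~\ref{thm:vizing}, as a disjoint union of triangles satisfies $P(G,3)/B(G,3) = (3/4)^{n/3}$. We have not determined the correct dependence on $q$, and we expect that both powers of the logarithm can be lowered.

\begin{conjecture}
    If $q \ge 2$ and $G$ has $n$ vertices and maximum degree less than $q$, then $P(G,q) = e^{\cO(n\log q)} B(G,q)$.
\end{conjecture}

Regular bipartite graphs, regular graphs of degree at least $(1/2+\varepsilon)n$ and even order, and the expanders in Theorem~\ref{thm:factorisations} all have the same number of 1-factorisations up to a factor of $e^{o(dn)}$. We do not know whether any assumption beyond the existence of one 1-factorisation is needed for this.

\begin{problem}
    Does every $d$-regular graph on $n$ vertices with at least one 1-factorisation have $((1+o(1))d/e^2)^{dn/2}$ of them as $d \to \infty$?
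\end{problem}

Proposition~\ref{prop:partial} remains valid with $q = d$ colours, so the difficulty lies in replacing Lemma~\ref{lem:reverse}, which needs a missing colour at every vertex.

\begin{thebibliography}{99}

\bibitem{alonfriedland} N. Alon and S. Friedland. The maximum number of perfect matchings in graphs with a given degree sequence. \emph{Electronic Journal of Combinatorics} 15 (2008), N13.

\bibitem{alonspencer} N. Alon and J. H. Spencer. \emph{The probabilistic method}. Fourth edition, Wiley, 2016.

\bibitem{anarirezaei} N. Anari and A. Rezaei. A tight analysis of Bethe approximation for permanent. In \emph{60th IEEE Symposium on Foundations of Computer Science}, 2019.

\bibitem{bernshteyndhawan} A. Bernshteyn and A. Dhawan. Fast algorithms for Vizing's theorem on bounded degree graphs. arXiv:2303.05408.

\bibitem{bilulinial} Y. Bilu and N. Linial. Lifts, discrepancy and nearly optimal spectral gap. \emph{Combinatorica} 26 (2006), 495--519.

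\bibitem{bregman} L. M. Br\`egman. Some properties of nonnegative matrices and their permanents. \emph{Soviet Mathematics Doklady} 14 (1973), 945--949.

\bibitem{cyclefactors} M. Christoph, N. Dragani\'c, A. Gir\~ao, E. Hurley, L. Michel, and A. M\"uyesser. Cycle-factors of regular graphs via entropy. arXiv preprint, 2025.

\bibitem{cucklerkahn} B. Cuckler and J. Kahn. Entropy bounds for perfect matchings and Hamiltonian cycles. \emph{Combinatorica} 29 (2009), 327--335.

\bibitem{egorychev} G. P. Egorychev. The solution of van der Waerden's problem for permanents. \emph{Advances in Mathematics} 42 (1981), 299--305.

\bibitem{falikman} D. I. Falikman. Proof of the van der Waerden conjecture regarding the permanent of a doubly stochastic matrix. \emph{Matematicheskie Zametki} 29 (1981), 931--938.

\bibitem{ferberjain} A. Ferber and V. Jain. 1-factorizations of pseudorandom graphs. \emph{Random Structures \& Algorithms} 57 (2020), 259--278. arXiv:1803.10361.

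\bibitem{fjs} A. Ferber, V. Jain, and B. Sudakov. Number of 1-factorizations of regular high-degree graphs. \emph{Combinatorica} 40 (2020), 315--344. arXiv:1803.10360.

\bibitem{gurvits} L. Gurvits. Unleashing the power of Schrijver's permanental inequality with the help of the Bethe approximation. arXiv:1106.2844.

\bibitem{keevash} P. Keevash. The existence of designs II. arXiv:1802.05900.

\bibitem{lee} H. Lee. A counting version of Petersen's 2-factor theorem. arXiv:2610.10424.

\bibitem{linialluria} N. Linial and Z. Luria. An upper bound on the number of Steiner triple systems. \emph{Random Structures \& Algorithms} 43 (2013), 399--406.

\bibitem{vanlint} J. H. van Lint and R. M. Wilson. \emph{A course in combinatorics}. Second edition, Cambridge University Press, 2001.

\bibitem{radhakrishnan} J. Radhakrishnan. An entropy proof of Bregman's theorem. \emph{Journal of Combinatorial Theory, Series A} 77 (1997), 161--164.

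\bibitem{resolutions} Resolutions of random designs and regular hypergraphs. Preprint, arXiv:2612.35504.

\bibitem{schrijver} A. Schrijver. Counting 1-factors in regular bipartite graphs. \emph{Journal of Combinatorial Theory, Series B} 72 (1998), 122--135.

\bibitem{sudakovvu} B. Sudakov and V. H. Vu. Local resilience of graphs. \emph{Random Structures \& Algorithms} 33 (2008), 409--433.

\bibitem{vizing} V. G. Vizing. On an estimate of the chromatic class of a $p$-graph. \emph{Diskretnyi Analiz} 3 (1964), 25--30.

\end{thebibliography}

\end{document}
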